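\documentclass[12pt]{article}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{conjecture}{Conjecture}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\HH}{\mathcal H}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\Lim}{Lim}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Chaotic Ballistic Orbits and Positive Metric Entropy for ABC Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the ABC flow has positive metric entropy for all parameters with $0<A\ll C\ll B$, and that open sets of ABC flows with this property accumulate at every ABC flow with $ABC=0$. In these flows, ballistic orbits with a positive Lyapunov exponent fill a set of positive volume. We first show that iterates of the return map near a separatrix approximate, on small discs, any prescribed area-preserving map. We then construct an open set of area-preserving maps that are chaotic on most of an invariant disc.
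\end{abstract}

\tableofcontents

\section{Introduction}

Particles in a steady three-dimensional flow can move chaotically, even when the velocity is a trigonometric polynomial that solves the Euler equations. For mixing, diffusion and front propagation, it matters how much of the fluid moves in this way. The classical methods produce horseshoes, which have zero volume. The chaotic regions seen in computations, on the other hand, appear to have positive volume. In this paper we prove that chaos of positive volume occurs in the flows for which it was first observed.

\subsection{ABC flows}

The Arnold--Beltrami--Childress flow \cite{Ar,Ch} on $\T^3$, where $\T=\R/2\pi\mathbb Z$, is
\begin{equation}\label{abc}
\begin{aligned}
\dot x&=A\sin z+C\cos y,\\
\dot y&=B\sin x+A\cos z,\\
\dot z&=C\sin y+B\cos x=:H(x,y).
\end{aligned}
\end{equation}
Isometries of $\T^3$ and time reversal allow us to permute $A,B,C$ and to change their signs. When $A=0$, the function $H$ is a first integral.

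Let $\lambda_+\ge0$ be the largest Lyapunov exponent, which is defined almost everywhere. By Pesin's formula \cite{Pe}, its average is the entropy of the flow with respect to volume, called the \emph{metric entropy}. So the metric entropy is positive exactly when $\lambda_+>0$ on a set of positive volume. Following \cite{MXYZ}, we call an orbit \emph{ballistic} if a coordinate of its lift to $\R^3$ grows linearly in time.

\subsection{KAM regions and chaotic layers}

Arnold \cite{Ar} proposed \eqref{abc} as a steady Euler flow whose streamlines should not be confined to surfaces. The computations of H\'enon \cite{He} and of Dombre et al.\ \cite{Do} show tubes of invariant tori, separated by chaotic layers.

When one parameter is small, KAM theory gives the tori and Melnikov's method gives horseshoes \cite{ZKLH,HZD}. First integrals have been excluded in several senses and parameter ranges \cite{Zi,MP,SL}. McMillen, Xin, Yu and Zlato\v s \cite{MXYZ} constructed ballistic periodic orbits in the near-integrable regime, and \cite{XYZ} did so for $A=B=C$. To our knowledge, no ABC flow was known to have positive metric entropy.

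Our main result is Theorem~\ref{main}. It says that if $C/B>0$ is small, then for \emph{every} sufficiently small $A>0$, a set of positive volume consists of ballistic orbits with $\lambda_+>0$. The same holds on an open set of parameters whose closure contains all triples with $ABC=0$.

The closest earlier results concern surface maps. Berger and Turaev \cite{BT} showed that positive metric entropy can be created by a small, specially chosen perturbation near an elliptic point. Recently OpenAI \cite{OA} proved that the standard map of the two-torus has positive metric entropy at all large parameters; see also \cite{Sl}. Neither statement applies to \eqref{abc}, which has only two essential parameters and can reproduce a given map only approximately. We therefore prove two further results.

\begin{enumerate}
\item[(i)] Rescaled iterates of the standard family, and of the separatrix maps of \eqref{abc}, approximate every area-preserving map (Theorem~\ref{universal}). We use the moduli of heteroclinic tangencies and the rescaling method of Gonchenko, Turaev and Shilnikov \cite{GTS}, together with Turaev's approximation theorem \cite{Tu}. In \cite{GTS} the map may be perturbed freely. Here each rescaling must itself create the additional parameter needed for the next one.
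\item[(ii)] There is an open set of area-preserving maps with positive entropy on an invariant disc (Theorem~\ref{open}). The strategy comes from \cite{OA}. One tracks the deficit from maximal growth over dyadic times, proves a product estimate across rapidly growing segments, and shows that cancellations are rare by matching past and future scales and counting patterns. We apply it to a new model, in which cancellations are obstructed by a mechanism that survives perturbation, and we finish with a direct induction. No result of \cite{OA} is assumed.
\end{enumerate}

\subsection{Applications to transport}

In the G-equation model of flame propagation, one ballistic orbit suffices for linear enhancement of the front speed \cite{XY}. In the KPP model, linear enhancement is instead governed by the $H^1$ first integrals of the flow \cite{Zl}. This raises the question of how ballistic sets of positive volume are organized, and the usual picture is a tube of invariant tori \cite{Do,MXYZ}.

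Theorem~\ref{main} shows that this picture is incomplete arbitrarily close to integrability. By Pesin theory \cite{Pe}, the flows in that theorem have an ergodic component of positive volume made of ballistic orbits. Every measurable first integral is almost everywhere constant on this component, and the closure of almost every streamline in it has positive volume.

\subsection{Organization of the paper}

In \S\ref{s2} we compute the return map near a separatrix and deduce the main theorem from (i) and (ii). These are proved in \S\ref{s3} and \S\ref{s4}, which are independent of each other. Some open questions are collected in \S\ref{s5}.

\section{Chaotic orbits near a separatrix}\label{s2}

We will use the \emph{separatrix map} \cite{Chi,TZ} on $\T\times(0,\infty)$,
\[
\Phi_{\Omega,\omega}(z,h)=(z',h'),\qquad z'=z+\omega-\Omega\log h,\quad h'=h+\sin z',
\]
and the \emph{standard map} $S_K(q,P)=(q+P,\;P+K\sin(q+P))$ on $\T\times\R$.

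\subsection{The return map}

\begin{lemma}\label{sep}
Let $B>C>0$ and $\Omega=(B-C)/\sqrt{BC}$. The following holds except at one value of $C/B$. For small $A=\eps>0$, the flow \eqref{abc} has an area-preserving return map $\Pi_\eps$ in coordinates $(z,h)$, such that
\[
\Pi_\eps-\Phi_{\Omega,\omega(\eps)}\to0\quad(\eps\to0),\qquad \omega(\eps)=\Omega\log(1/\eps)+\mathrm{const},
\]
in $C^\infty$ on compact subsets of $\{h>0\}$. Each return increases $y$ by $2\pi$.
\end{lemma}

\begin{proof}
For $\eps=0$ the circle $(x,y)=(0,-\pi/2)$ is a hyperbolic periodic orbit with $H=B-C$. It has a homoclinic surface on which $x>0$ and $y$ increases by $2\pi$. With $s=\sqrt{BC}\,t$ and $\tanh s_0=k:=\sqrt{C/B}$, the orbits on this surface satisfy
\[
\tan\frac x2=\frac{\sinh s_0}{\cosh s},\qquad z=z_0+\Omega s.
\]
Take the section $\{y=\pi/2\}$ near the circle $s=0$. Its flux form is $dp\wedge dz$, where $p=-B\cos x+\eps x\cos z$. The invariant manifolds of the perturbed periodic orbit meet it in graphs $p=p^{s}(z)$ and $p=p^u(z)$.

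We have $\dot H=\eps\,\mathrm{Re}[(C\cos y+iB\sin x)e^{iz}]$, and $p=C-H$ on the section when $\eps=0$. Melnikov's formula therefore gives
\[
p^u(z)-p^s(z)=-\eps\,\mathrm{Re}(e^{iz}J)+O(\eps^2),\qquad J=\int_\R\frac{d(x+iy)}{ds}e^{i\Omega s}ds.
\]
The function $d(x+iy)/ds$ changes sign under $s\mapsto s+i\pi$. Its poles in $0<\mathrm{Im}\,s<\pi$ are $i\pi/2\pm s_0$, with residues $1\pm i$. Hence
\[
J=i\mathfrak m,\qquad \mathfrak m=\frac{2\pi(\cos\Omega s_0-\sin\Omega s_0)}{\cosh(\pi\Omega/2)}.
\]
The quantity $\Omega s_0=1-\sum_{j\ge1}2k^{2j}/(4j^2-1)$ decreases from $1$ to $0$ on $0<k<1$. So $\mathfrak m$ vanishes for only one $k$, which we exclude.

Near the periodic orbit we use $z$ as time. The system is then Hamiltonian for the form $H\,dx\wedge dy$. It has Moser's normal form \cite{Mo1,TZ}, analytic also in $\eps$:
\[
d\xi/dz=\Lambda(I,\eps)\xi,\qquad d\zeta/dz=-\Lambda(I,\eps)\zeta,\qquad I=\xi\zeta,\quad\Lambda(0,0)=1/\Omega.
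\]
For $\eps=0$ we may take the coordinates independent of $z$, and then $I$ is a function of $H$. An orbit that leaves the section at $(z,p)$ with small $p-p^s(z)>0$ returns at a point $(z',p')$, where
\[
I=a^s\,(p-p^s(z))=a^u\,(p'-p^u(z')),\qquad z'-z=-\frac{\log I}{\Lambda(I,\eps)}+t^s+t^u.
\]
Here $a^s,t^s$ are analytic in $(z,p,\eps)$ and $a^u,t^u$ in $(z',p',\eps)$. For $\eps=0$ they do not depend on the angles, and $a^s=a^u>0$. With $h=(p-p^s(z))/(\eps|\mathfrak m|)$, these equations become
\[
h'=h\pm\sin z'+O(\eps),\qquad z'=z+\omega(\eps)-\Omega\log h+O(\eps\log\eps).
\]
The same error bounds hold for all derivatives. A shift of $z$ by $\pi$ fixes the sign.
\end{proof}

\subsection{Existence of a positive volume of chaotic orbits}

A \emph{renormalization} of an area-preserving map $f$ is a map $\psi^{-1}\circ f^n\circ\psi$, where $n\ge1$ and $\psi$ is a smooth embedding of a planar disc with constant Jacobian. For a family $\mathcal F$ of maps, let $\Lim\mathcal F$ be the set of area-preserving diffeomorphisms of $\R^2$ that are, on each closed disc, $C^\infty$ limits of renormalizations of members of $\mathcal F$. Clearly $\Lim(\Lim\mathcal F)=\Lim\mathcal F$. All area-preserving maps below also preserve orientation.

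\begin{theorem}\label{main}
Let $\mathcal C$ be the interior of the set of $(A,B,C)$ for which the ballistic orbits of \eqref{abc} with $\lambda_+>0$ fill a set of positive volume.

(a) There is $\rho>0$ such that for $0<C<\rho B$, there is $A_0(B,C)>0$ with $(A,B,C)\in\mathcal C$ whenever $0<|A|<A_0$.

(b) The closure of $\mathcal C$ contains every triple with $ABC=0$.

\noindent In particular, all flows with parameters in $\mathcal C$ have positive metric entropy.
\end{theorem}

\begin{proof}
Let $\mathcal U$ be the open set from Theorem~\ref{open}. Call a map \emph{rich} if it has a renormalization in $\mathcal U$. This property persists under area-preserving perturbations that are $C^\infty$ small on a suitable compact set.

Suppose that $\Pi_\eps$ is rich. Then some iterate has a compact invariant disc, with a positive exponent on a subset of positive area. Return times are bounded on this disc, so the orbits through that subset are ballistic and have $\lambda_+>0$. They fill a positive volume. The same applies to nearby parameters, so $(\eps,B,C)\in\mathcal C$.

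(a) By Theorem~\ref{universal}, $S_{K_0}$ is rich for some $K_0>0$. Given $\Omega$ and $\omega$, the solutions $h_*$ of $\Omega\log h_*\equiv\omega\pmod{2\pi}$ form a geometric progression with ratio $e^{2\pi/\Omega}$. Choose one with $K:=\Omega/h_*=K_0+O(1/\Omega)$. In the coordinates $q=z+\pi$, $P=-K(h-h_*)$, the map $\Phi_{\Omega,\omega}$ is
\[
q'=q-\Omega\log(1-P/\Omega),\qquad P'=P+K\sin q'.
\]
This tends to $S_{K_0}$ on compact sets as $\Omega\to\infty$, uniformly in $\omega$. So for large $\Omega$, the maps $\Phi_{\Omega,\omega}$ are rich for all $\omega\in\T$. Lemma~\ref{sep} and compactness of $\T$ show that $\Pi_\eps$ is rich for all small $\eps$.

(b) By Theorem~\ref{universal}, there is a dense set of $\Omega>0$ for which some $\Phi_{\Omega,\omega}$ is rich. For such $\Omega$ we have $\omega(\eps)\equiv\omega$ along a sequence $\eps\to0$. Hence $(0,B,C)\in\overline{\mathcal C}$ for a dense set of ratios $C/B\in(0,1)$. The symmetries of \eqref{abc} finish the proof.
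\end{proof}

\section{Renormalizations of the return maps}\label{s3}

\subsection{Polynomial recurrences}

Let $\HH(d_1,\dots,d_m)$ be the set of period maps $(q_0,q_1)\mapsto(q_m,q_{m+1})$ of the $m$-periodic recurrences
\begin{equation}\label{chain}
b_{j-1}q_{j-1}+b_jq_{j+1}=\phi_j(q_j),
\end{equation}
where $b_j\ne0$ and $\phi_j$ is a polynomial of degree at most $d_j$. These maps preserve area. We write $\HH_m=\HH(2,\dots,2)$, with $m$ entries.

\begin{lemma}\label{merge}
If all $d_j\ge2$ and $k=\sum(d_j-1)$, then $\HH(d_1,\dots,d_m)\subset\Lim\HH_k$.
\end{lemma}

\begin{proof}
It suffices to approximate one equation $bq_-+b'q_+=\phi(q)$ of degree exactly $d+1$ by two equations of degrees at most $d$ and $2$. The local inverse of $t\mapsto t-\eps t^2$ is $\sum_{i\ge0}c_i\eps^it^{i+1}$, where the $c_i>0$ are the Catalan numbers. Choose $\Lambda$ so that $-\Lambda c_d\eps^d$ is the leading coefficient of $\phi$, and consider
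\[
bq_-+\Lambda\tilde q=\phi(q)+\Lambda\sum_{i\le d}c_i\eps^iq^{i+1},\qquad
\Lambda q+b'q_+=\Lambda(\tilde q-\eps\tilde q^2).
\]
These equations have the required degrees. They give $\tilde q=q+O(\eps)$ and $b'q_+=\phi(q)-bq_-+O(\eps)$.
\end{proof}

\subsection{Creating parameters from tangencies}

Near a quadratic tangency, two curves are graphs whose difference has one critical point. We call its critical value the \emph{splitting distance}. Tangencies in a family are \emph{independent} if their splitting distances have linearly independent differentials with respect to the parameters.

\begin{proposition}\label{gain}
Let $m\ge1$, and let $f_\mu$ be an analytic family of area-preserving maps, with $\mu$ in an open subset of $\R^{m+1}$. Suppose that along an arc $\Gamma$ of parameters:
\begin{enumerate}
\item[(i)] there are saddle fixed points $O_1,O_2$, with expanding multipliers $\lambda_1,\lambda_2$ of opposite signs, and transverse heteroclinic orbits in both directions;
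\item[(ii)] $W^u(O_1)$ and $W^s(O_2)$ have $m$ independent quadratic tangencies;
\item[(iii)] $\log|\lambda_1|/\log|\lambda_2|$ is not constant.
\end{enumerate}
Then $\HH_{m+1}\subset\Lim\{f_\mu\}$.
\end{proposition}

\begin{proof}
Here $o(1)$ denotes holomorphic functions that tend to zero on a fixed complex neighborhood, and so do so with all derivatives. Near each saddle there are analytic area-preserving coordinates in which the map is $(\xi,\zeta)\mapsto(\Lambda\xi,\zeta/\Lambda)$, with $\Lambda=\Lambda(\xi\zeta,\mu)$ \cite{Mo1}. An orbit segment of length $n$ from $(\xi,\zeta)$ to $(\bar\xi,\bar\zeta)$ is therefore determined by $(\zeta,\bar\xi)$, and
\begin{equation}\label{cross}
\xi=\lambda^{-n}(\bar\xi+o(1)),\qquad\bar\zeta=\lambda^{-n}(\zeta+o(1)).
\end{equation}
Fix $\mu_0\in\Gamma$ at which the ratio in (iii) is irrational and has nonzero derivative along $\Gamma$.

\emph{One more tangency.} By (i), each saddle has a transverse homoclinic point. By \eqref{cross}, near the first tangency there are pieces of $W^u(O_1)$ and $W^s(O_2)$ displaced from the original pieces by $\lambda_1^{-n}$ and $\lambda_2^{-n'}$ times functions with nonvanishing limits. Along $\Gamma$, their splitting distance is
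\[
\lambda_1^{-n}(u+o(1))-\lambda_2^{-n'}(v+o(1)),\qquad u,v\ne0.
\]
Choose the parities of $n,n'$ so that the two terms have the same sign. The splitting distance then vanishes when
\[
\log|\lambda_1|-\frac{n'}n\log|\lambda_2|=O(1/n),
\]
with the error bounded in $C^1$. Letting $n'/n$ tend to the ratio at $\mu_0$, we obtain simple zeros $\mu_*\in\Gamma$ arbitrarily close to $\mu_0$. At $\mu_*$ there are $m+1$ independent quadratic tangencies.

\emph{Rescaling.} Fix $\mu_*$ and index the tangencies by $i$ modulo $m+1$. Near the $i$th one, take area-preserving coordinates $(x_i,p_i)$ in which both curves are graphs over $x_i$. Fix integers $k_i,k_i'$.

Consider orbits that start near the $i$th tangency and spend $n+k_i'$ steps near $O_2$. They then follow a fixed transverse heteroclinic orbit, spend $n+k_i$ steps near $O_1$, and arrive near the next tangency. By \eqref{cross} and transversality, such an orbit is determined by $(x_i,x_{i+1})$:
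\[
p_i=\sigma_i(x_i,x_{i+1}),\qquad p_{i+1}=\upsilon_i(x_i,x_{i+1}).
\]
As $n\to\infty$, the functions $\sigma_i$ and $\upsilon_i$ tend to the stable and the unstable graph, respectively. The chain rule and preservation of area give
\begin{equation}\label{coupling}
\partial_2\sigma_i=-\partial_1\upsilon_i=s\,\lambda_1^{-k_i}\lambda_2^{-k_i'}(\kappa_i+o(1)),\qquad s=(\lambda_1\lambda_2)^{-n},
\end{equation}
where $\kappa_i$ is a nonvanishing function independent of $k_i,k_i'$.

Consecutive passages fit together when
\[
E_i:=\sigma_i(x_i,x_{i+1})-\upsilon_{i-1}(x_{i-1},x_i)=0.
\]
Let $a_i\in\R$ be arbitrary. Since the tangencies are quadratic and independent, the implicit function theorem gives centers $x_i^*$ and a parameter $\mu\to\mu_*$ at which $E_i=s^2a_i$ and $\partial_{x_i}E_i=0$. Put $x_i=x_i^*+sX_i$. Then \eqref{coupling} yields
\[
s^{-2}E_i\to a_i+c_iX_i^2+b_iX_{i+1}+b_{i-1}X_{i-1},\qquad b_i=\kappa_i\lambda_1^{-k_i}\lambda_2^{-k_i'},
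\]
where $c_i\ne0$ depends only on the $i$th tangency. Hence the return map converges to the period map of this recurrence, in the coordinates
\[
X_0\quad\text{and}\quad-\frac{p_0-\upsilon_{-1}(x_{-1}^*,x_0)}{s^2b_{-1}}=X_{-1}+o(1).
\]
These coordinates have constant Jacobian.

Affine changes of the individual variables bring any recurrence \eqref{chain} with $\deg\phi_j=2$ to the form just obtained, with the given $c_i$. The $a_i$ are free. Each $b_i$ can be multiplied independently by any element of the group generated by $\lambda_1,\lambda_2$. At $\mu_0$ this group is dense in $\R\setminus\{0\}$. Thus any prescribed $b_i$ are attained with a relative error that tends to zero as $\mu_*\to\mu_0$. Since $\Lim\{f_\mu\}$ is closed, it contains $\HH_{m+1}$.
\end{proof}

\subsection{Approximation of arbitrary maps}

\begin{theorem}\label{universal}
Let $J\subset(0,\infty)$ be a nonempty open interval. Each of the sets $\Lim\{S_K:K>0\}$ and $\Lim\{\Phi_{\Omega,\omega}:\Omega\in J,\ \omega\in\T\}$ contains every smooth area-preserving diffeomorphism of $\R^2$.
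\end{theorem}

\begin{proof}
Turaev \cite{Tu} proved that any such diffeomorphism is, on compact sets, a $C^\infty$ limit of compositions of maps $(x,y)\mapsto(y,\phi(y)-x)$ with polynomial $\phi$. By Lemma~\ref{merge}, it suffices to obtain $\HH_m$ for every $m\ge2$.

We will verify the hypotheses of Proposition~\ref{gain} by the anti-integrable method \cite{AA}. A recurrence is viewed as an equation in $\ell^\infty$ that becomes explicitly solvable in a limit. Its limit solutions are continued by the implicit function theorem, and eventually periodic ones continue to heteroclinic orbits. Such an orbit is transverse if the linearized equation is invertible. It is a quadratic tangency if eliminating all variables but one leaves a scalar equation with a root of multiplicity two. The critical value of that equation is the splitting distance, up to a nonvanishing factor.

\emph{Step 1: separatrix maps give $\HH_2$.} Orbits of $\Phi_{\Omega,\omega}$ correspond to solutions of
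\[
h_j-h_{j-1}=\sin z_j,\qquad h_j=\exp\frac{\omega+z_j-z_{j+1}-2\pi n_j}{\Omega},\qquad n_j\in\mathbb Z.
\]
If all $n_j=n\to\infty$, the limit equations are $\sin z_j=0$. This gives saddles $z=0$ and $z=\pi$ with transverse connections. Their traces are $2\mp K$, where $K=\Omega e^{(2\pi n-\omega)/\Omega}$.

Now keep $n_0=0$. The limit equations at $j=0,1$ become $h_0=\sin z_0=-\sin z_1$. On the branch $z_1=-z_0$, $0<z_0<\pi/2$, they reduce to
\[
\Omega\log\sin z_0-2z_0=\omega.
\]
The left side has a nondegenerate maximum at $\cot z_0=2/\Omega$. For large $n$ we get an arc of tangencies, parametrized by $\Omega$ in a subinterval of $J$ and unfolded by $\omega$. On it, $\log K=2\pi n/\Omega+O(1)$ is not constant. The ratio in (iii) is an analytic function of $K>4$, different from $1$ and tending to $1$ as $K\to\infty$. So (iii) holds, and Proposition~\ref{gain} applies with $m=1$.

\emph{Step 2: standard maps give a two-parameter family.} We claim that $\Lim\{S_K\}$ contains the period maps of
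\begin{equation}\label{two}
x_j^2+\mu_1=y_j+\sigma^3y_{j-1},\qquad y_j^2+\mu_2=x_j+\sigma^3x_{j+1}
\end{equation}
whenever $\mu_1=\mu_2$ and $\sigma>0$.

Orbits of $S_K$ satisfy $q_{j-1}+q_{j+1}\equiv\phi(q_j)\pmod{2\pi}$, where $\phi(q)=2q+K\sin q$. Fix $\alpha_1,\alpha_2\in(0,\pi/2)$ and $\mu\in\R$. Let $K$ be large and range over an interval of length $10$. Take integers $n_i$ with $2\pi n_i/K=\sin\alpha_i+O(1/K)$. The implicit function theorem gives $a_i=\alpha_i+O(1/K)$ and $c=\pi/2+O(1/K)$, continuous in $K$, such that
\[
\phi(a_i)=c-a_i+2\pi n_i,\qquad\phi'(c)=\sum_{i=1,2}\frac{v_i}{v_i^2-1},\qquad v_i:=\phi'(a_i).
\]
Since $\phi(c)-a_1-a_2=K+\mathrm{const}+o(1)$, we can choose $K$ so that this number is congruent to $\mu K^{-5}$.

Consider orbits near the periodic pattern $c,a_1,-a_1,-c,-a_2,a_2$. Its sines sum to zero, so it closes up on the cylinder. Write $q_{3j}=(-1)^j(c+K^{-3}X_j)$. The equations at the intermediate sites give
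\[
q_1=a_1+K^{-3}\,\frac{v_1X_0-X_1}{v_1^2-1}+O(K^{-8}),
\]
and the analogous formulas at the other sites. In particular $(X_{-1},X_0)$ are affine coordinates up to $o(1)$. The remaining equations, multiplied by $K^5$, converge to
\[
\tfrac12X_j^2-\mu=\frac{X_{j\pm1}}{\cos^2\alpha_1}+\frac{X_{j\mp1}}{\cos^2\alpha_2},
\]
with the upper signs for even $j$. Scaling $X$ proves the claim.

\emph{Step 3: from \eqref{two} to $\HH_2$, and from $\HH_2$ to $\HH_3$.} Put $\mu_{1,2}=-\frac34-\sigma^2\nu\pm\sigma^3\mu$ in \eqref{two}. At $\sigma=0$ the pair $(x_j,y_j)=(\frac32,\frac32)$ is a nondegenerate solution; call such a site \emph{far}. At the other sites write
\[
x_j=-\tfrac12+\sigma w_j+\sigma^2r_j,\qquad y_j=-\tfrac12-\sigma w_j+\sigma^2r_j.
\]
Divide the sum of the two equations by $\sigma^2$ and their difference by $\sigma^3$. At $\sigma=0$ we get
\[
2r_j=w_j^2-\nu,\qquad w_j^3-\nu w_j+\mu=\mathbf 1_{\{j-1\text{ far}\}}-\mathbf 1_{\{j+1\text{ far}\}}.
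\]
We work near $\mu=0$, $4\nu^3=27$. The constant solutions $w=0$ and $w=\sqrt\nu$ give saddles $O_1,O_2$ with transverse connections. The trace at a fixed point is $(4xy-1)\sigma^{-3}-\sigma^3$. Hence $\lambda_1\sim2\nu/\sigma$ and $\lambda_2\sim-4\nu/\sigma$.

Make only the site $0$ far, and take $w_j=0$ for $j\le-2$ and $w_j=\sqrt\nu$ for $j\ge2$. The equations at $j=\pm1$ each have one simple and one double root. Choosing the double root at exactly one of these sites gives two tangencies. Their splitting distances at $\sigma=0$ are $2(\nu/3)^{3/2}-1\pm\mu$.

Thus there is one independent tangency in the family $\mu=0$, and there are two in the full family. In both cases they persist along an arc parametrized by small $\sigma>0$. The ratio in (iii) differs from $1$ and tends to $1$ as $\sigma\to0$. Proposition~\ref{gain} gives $\HH_2\subset\Lim\{S_K\}$ and $\HH_3\subset\Lim\HH_2$.

\emph{Step 4: from $\HH_m$ to $\HH_{m+1}$ for $m\ge3$.} By Lemma~\ref{merge} we may use the following family in $\HH(m,2)$:
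\[
\phi(x_j)=ay_{j-1}+y_j,\qquad y_j^2-1=\sigma(x_j+ax_{j+1}).
\]
Here $a$ is near $1$, and $\phi$ is $T_m-1$ plus a small polynomial of degree at most $m-2$, with $T_m$ the Chebyshev polynomial. There are $m+1$ parameters.

At $\sigma=0$, $a=1$, $\phi=T_m-1$, each $y_j$ is a sign. The pair $(y_{j-1},y_j)=(+,+)$ admits the simple root $\bar x>1$ of $T_m=3$. A pair of different signs admits the simple root $x=1$. The constant pattern $+$ and the alternating pattern give saddles $O_1,O_2$ of the second iterate, with transverse connections and
\[
\lambda_1\sim4T_m'(\bar x)^2\sigma^{-2},\qquad\lambda_2\sim-4T_m'(1)^2\sigma^{-2}.
\]

The $m-1$ critical points $c$ of $T_m-1$ have critical values $-2$ or $0$. Each gives a tangency when used once in a pattern leading from $O_1$ to $O_2$, with the pair $(-,-)$ or $(+,-)$ respectively. Since $m\ge3$, the value $0$ occurs, and one such point gives a further tangency with the pair $(-,+)$. At $\sigma=0$ the splitting distances of the three types are
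\[
\phi(c)+a+1,\qquad\phi(c)-a+1,\qquad\phi(c)+a-1.
\]
These $m$ functions are independent. As $T_m'(\bar x)>T_m'(1)$, condition (iii) follows as in Step 3. Proposition~\ref{gain} completes the induction.
\end{proof}

\section{An open set of maps with positive entropy}\label{s4}

\begin{theorem}\label{open}
There is a smooth area-preserving diffeomorphism $f_0$ of $\R^2$ with the following property. Its restriction to $\{|z|\le10\}$ has a $C^\infty$ neighborhood $\mathcal U$, among area-preserving embeddings, in which every map has a compact invariant disc and a positive Lyapunov exponent on at least $99\%$ of the area of that disc.
\end{theorem}

In this section $z=(x,y)$ denotes a point of the plane. The map $f_0$ is a smoothed baker's map. Its unstable direction is horizontal, while its stable direction varies like a cubic polynomial at every scale. This mismatch will prevent the future of an orbit from undoing the stretching accumulated in its past.

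\subsection{The model and the growth deficit}

Let $M$ be a large integer, $\tau=M^{-1/10}$ and $Q=[0,1]^2$. Put
\[
I=\big((2x-1)^{2p}+(2y-1)^{2p}\big)^{1/p},\qquad p=\lceil1/\tau\rceil,
\]
and let $\vartheta\in\R/\mathbb Z$ be the normalized sector area along the level curves of $I$. Fix a smooth function $\chi_0$ equal to $1$ on $(-\infty,0]$ and to $0$ on $[1/2,\infty)$. The map
\[
R_a(I,\vartheta)=\big(I,\ \vartheta-\tfrac14\chi_0((I-a)/\tau)\big)
\]
preserves area. It equals the quarter turn $(x,y)\mapsto(y,1-x)$ on $\{I\le a\}$, and the identity on $\{I\ge a+\tau/2\}$.

Let $\Sigma^t$ be the Hamiltonian flow obtained by cutting off $y^2/2$ between $[\tau,1-\tau]^2$ and $\partial Q$. On the strip $i/M\le x\le(i+1)/M$ of $Q$, apply $R_{1-\tau}\circ\Sigma^{t_i}$ in the coordinates $(Mx-i,y)$, where $t_i=M^{-9}(i/M)^3$. Then apply $R_{1+\tau}^{-1}$ to the whole plane. This defines $f_0$. Set
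\[
G_i(a)=\{(x,y):Mx-i\in[a,1-a],\ y\in[a,1-a]\}.
\]
On the \emph{branch} $G_i(2\tau)$ we have
\begin{equation}\label{model}
f_0(x,y)=\Big(Mx-i+t_iy,\ \frac{i+y}M\Big).
\end{equation}
All cutoffs have scale $\tau$, and $\Sigma^{t_i}$ is $C^4$ close to the identity. So the derivatives of $f_0^{\pm1}$ of orders one to four are bounded by $\frac12M^L$, for an absolute constant $L\ge2$.

Fix a sufficiently small $\eta>0$. We write $O(\eta)$ for a quantity bounded by a numerical multiple of $\eta$. Fix an integer $k_0\ge(L+100)/\eta$ and put $\delta=1/(2k_0)$. Implicit constants in $\lesssim$ never depend on $M$.

The map $f_0$ is an integrable twist on an annulus inside $\{1+\tau<I<1+2\tau\}$. By Moser's twist theorem \cite{Mo2}, every area-preserving $f$ close enough to $f_0$ has an invariant circle there. This circle bounds an invariant disc $D\supset Q$ of area $1+O(\tau)$. We take $\mathcal U$ so small that this holds, that the above derivatives of $f^{\pm1}$ are at most $M^L$ within distance one of $D$, and that $f^{\pm1}-f_0^{\pm1}$ have $C^4$ norm at most $M^{-100k_0}$ there.

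Fix $f\in\mathcal U$, and let $\PP$ be normalized area on $D$. Write
\[
z_j=f^j(z),\quad T_{i,j}=Df^{j-i}(z_i),\quad T_j=T_{0,j},\quad F_j=T_{j,j+1},\quad g(i,j)=\log_M\|T_{i,j}\|.
\]
Let $G=\bigcup_iG_i(4\tau)$, so that $\PP(G)\to1$ as $M\to\infty$. For $i\le j$ define the \emph{deficit}
\[
\Delta(i,j)=\sum_{i\le k<j}\Big(\log_M(2M)+L\min\{1,M^3\dist(z_k,G)\}\Big)-g(i,j).
\]
It is stationary, nonnegative and superadditive. It grows by at most $3L$ when the interval is extended by one step.

Call the step $z_k\mapsto z_{k+1}$ \emph{good} if $\dist(z_k,G)<M^{-3}$. Any other step has deficit at least $1$, so
\begin{equation}\label{growth}
j-i-\Delta(i,j)\le g(i,j)\le(1+\eta)(j-i)+L\Delta(i,j).
\end{equation}
By \eqref{model}, a step that starts or ends within $M^{-1.15}$ of the corresponding point of a good step lies in the same branch as that step.

Let $s_k$ be a unit vector most contracted by $T_k$. For any unit vector $w$ we have $|T_kw|\ge\|T_k\|\,|w\wedge s_k|$. Taking $w=s_j$ gives, for $j,k$ of either sign,
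\begin{equation}\label{angle}
|s_j\wedge s_k|\le\frac{\|T_{j,k}\|}{\|T_j\|\,\|T_k\|}.
\end{equation}
In particular,
\begin{equation}\label{angle2}
|s_k\wedge s_n|\le M^{3\Delta(0,n)-2k}\qquad(0<k\le n).
\end{equation}

\subsection{Regular times and a product estimate}

A time $j\in[a,b]$ is \emph{regular for $[a,b]$} if every subinterval with endpoint $j$ has deficit at most $\delta$ times its length. Select offending intervals greedily, once from each end. Superadditivity then shows that
\begin{equation}\label{pliss}
\text{at most }2\Delta(a,b)/\delta\text{ times are not regular for }[a,b].
\end{equation}
Within $[a,b]$, the first $k_0$ steps on either side of a regular time are good.

Suppose that $0$ is regular for $[0,n]$ on the orbit of $z$. We say that $z'$ \emph{follows} $z$ for $n$ steps if the following holds for each $0\le j<n$: the $j$th steps of the two orbits lie in the same branch when $j<k_0$, and $|z_j'-z_j|\le M^{-j/4}$ when $j\ge k_0$. By the choice of $k_0$, we then have
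\begin{equation}\label{derivs}
\|Df(z_j')\|\le2M^{1+\eta j},\qquad\|D^pf(z_j')\|\le M^{-100+\eta j}\quad(p=2,3,4).
\end{equation}
The next lemma is a version of the familiar estimates for most contracted directions \cite{BC}. Primes on matrices refer to the orbit of $z'$.

\begin{lemma}\label{follow}
If $z'=(x,y)$ follows $z$ for $n$ steps, then $\frac12\le\|T'_{j,k}\|/\|T_{j,k}\|\le2$ for $0\le j\le k\le n$. Moreover, at $z'$ and for $k\ge1$:
\begin{enumerate}
\item[(a)] $\|T_k\|=M^{(1+O(\eta))k}$, \ $|s_k\wedge s_n|\le M^{-(2-O(\eta))k}$, \ and $|T_ks_n|\le M^{-(1-O(\eta))k}$;
\item[(b)] $\|T_{j,k}\|\le\|T_k\|M^{-(1-O(\eta))j}$;
\item[(c)] the direction $s_k$ has derivative of norm at most $1$ with respect to $z'$;
\item[(d)] $s_k$ is parallel to $\big(-M^{-10}(x^3+O(1/M)),\,1\big)$.
\end{enumerate}
The same holds with time reversed, except that (d) becomes: $s_{-k}$ is within $M^{-50}$ of horizontal for $k\ge k_0$.
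\end{lemma}

\begin{proof}
Consider $z$ first. The first claim in (a) is \eqref{growth}. The second follows by summing \eqref{angle} over consecutive times, and it implies the third. For a unit vector $w$, the pair $T_jw,T_jw^\perp$ is a basis of determinant one. Hence
\begin{equation}\label{basis}
\|T_{j,k}\|\le|T_jw|\,|T_kw^\perp|+|T_jw^\perp|\,|T_kw|.
\end{equation}
Taking $w=s_n$ proves (b).

By (a), (b) and $\|T_{l,k}\|\ge\|T_k\|/\|T_l\|$, we have
\[
\|T_{j+1,k}\|\,\|T_{l,j}\|\le M^{O(\eta)j}\|T_{l,k}\|\qquad(l\le j<k).
\]
Also $\|F_j'-F_j\|\le M^{-50-j/8}$. Induction on $k$ in the identity
\[
T'_{l,k}-T_{l,k}=\sum_{l\le j<k}T_{j+1,k}(F_j'-F_j)T'_{l,j}
\]
now gives $\|T'_{l,k}-T_{l,k}\|\le\frac12\|T_{l,k}\|$. The proofs of (a) and (b) therefore apply at $z'$ too.

For (c), let $\partial$ be a unit directional derivative. Differentiating $\langle T_ks_k,T_ks_k^\perp\rangle=0$ gives
\[
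|\partial s_k|\lesssim\frac{|(\partial T_k)s_k|}{\|T_k\|}+\frac{\|\partial T_k\|}{\|T_k\|^3}.
\]
By the chain rule, \eqref{derivs}, (a) and (b), this is at most a constant times
\[
\sum_{j<k}M^{-100+O(\eta)j}\big(|T_js_k|+\|T_j\|\,\|T_k\|^{-2}\big)\lesssim M^{-100}.
\]
For $k\le k_0$, both forms of (d) follow by multiplying the triangular matrices given by \eqref{model}. For larger $k$ we use (a).
\end{proof}

For an interval $J\subset\R$, let $\hat J$ be its $10L$-neighborhood.

\begin{lemma}\label{product}
Let $a,b\ge k_0$. Let $\Delta^-$ and $\Delta^+$ be the deficits of fixed subintervals of $[-a,0]$ and $[0,b]$. For all intervals $J^\pm$,
\[
\PP\big(0\text{ is regular for }[-a,b],\ \Delta^-\in J^-,\ \Delta^+\in J^+\big)\lesssim\PP(\Delta^-\in\hat J^-)\,\PP(\Delta^+\in\hat J^+).
\]
\end{lemma}

\begin{proof}
Let $z$ belong to the event $X$ on the left. Integrate the direction field $s_b$ starting from $z$. As long as the points $z'$ of the curve follow $z$ for $b$ steps, Lemma~\ref{follow} shows that the curve has slope $|dx/dy|\le2M^{-10}$, and that
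\[
|z_j'-z_j|\le M^{-(1-O(\eta))j}\qquad(1\le j\le b).
\]
While $3\tau\le y\le1-3\tau$, these bounds imply the conditions for following with room to spare. (For step $0$ use the slope, and for step $1$ use its endpoint.) So the curve extends over this whole range of $y$. Along it, $\Delta^+$ differs from its value at $z$ by at most $\log_M2+L\sum_j\min\{1,M^{3-j/2}\}\le10L$.

We claim that the slope of $s_b$ is uniformly Lipschitz on the union of these curves. Take two of its points, at distance $d$. If $d\ge M^{-9}$, the slope bound suffices. Otherwise let $k\le b$ be maximal with $d\le M^{-3k/2}$, so that $k\ge6$. By the same continuity argument, the ball of radius $M^{-3k/2}$ around the first point follows the corresponding point of $X$ for $k$ steps, since its images have diameter at most $M^{-k/3}$. By (c), the directions $s_k$ at our two points differ by at most $d$. If $k<b$, then (a) gives $|s_k\wedge s_b|\le M^{-3(k+1)/2}\le d$ at both points. This proves the claim.

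Extend the slope to a function on $\R^2$ with the same bound and Lipschitz constant. Let $\pi^+(z)$ be the abscissa at height $1/2$ of the integral curve through $z$. By Gronwall's inequality, the maps between horizontal sections of $Q$ along these curves are uniformly bi-Lipschitz. Hence $|\pi^+(X)|\lesssim\PP(\Delta^+\in\hat J^+)$.

Define $\pi^-$ in the same way from the nearly horizontal field $s_{-a}$. The two fields are uniformly transverse, so $(\pi^+,\pi^-)$ is uniformly bi-Lipschitz on $Q$. Therefore $\PP(X)\lesssim|\pi^+(X)|\,|\pi^-(X)|$.
\end{proof}

\subsection{Cancellations are rare}

We will compare $s_n$ and $s_{-n}$ along a line $z+tv$, where $|v|=1$. Let $u_l(t)=T_l(z+tv)v$ and $u_l^*=u_l^\perp/|u_l|^2$. Preservation of area gives
\[
F_lu_l^*=u_{l+1}^*+\beta_lu_{l+1},\qquad\beta_l=\frac{\langle F_lu_l^\perp,u_{l+1}\rangle}{|u_l|^2|u_{l+1}|^2}.
\]
Consequently, if $T_k(v^\perp+\Theta v)$ is parallel to $u_k^\perp+\varsigma u_k$, then
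\begin{equation}\label{slope}
\Theta=-\sum_{l<k}\beta_l+\frac{\varsigma}{|u_k|^2}.
\end{equation}

\begin{lemma}\label{straight}
Let $k\ge k_0$ be regular for $[0,k]$ on the orbit of $z$. Let $\Lambda=\|T_k(z)\|$, and suppose that $|u_k(0)|\ge\Lambda/2$. Then on $|t|\le\tau^2/\Lambda$ we have $|u_k(t)-u_k(0)|\le M^{-50}\Lambda$, and $\sum_{l<k}\beta_l(t)$ is within $M^{-50}\Lambda^{-2}$ of a polynomial of degree at most two. The same holds with time reversed.
\end{lemma}

\begin{proof}
Put $\gamma_l(t)=f^l(z+tv/\Lambda)$ for $|t|\le\tau^2$, and write $j=k-l$. We apply Lemma~\ref{follow} backwards from time $k$. As long as $\gamma_k(t)$ follows $z_k$, part (b) gives
\[
|\dot\gamma_l|\le2M^{-(1-O(\eta))j}.
\]
Since $\tau^2=M^{-0.2}$, this implies the conditions for following with room to spare. So they hold for all $|t|\le\tau^2$.

For $p=2,3,4$ we have $\gamma_l^{(p)}=\sum_{i<l}T_{i+1,l}N_i$, where $N_i$ collects the terms of the chain rule that contain a higher derivative of $f$. By \eqref{derivs} and induction on $p$,
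\[
|N_i|\lesssim M^{-100-(p-O(\eta))(k-i)}.
\]
By \eqref{growth}, $\|T_{i+1,l}\|\le2M^{l-i+O(\eta)(k-i)}$. Summing over $i$ gives
\[
|\gamma_l^{(p)}|\le M^{-99-(p-O(\eta))j}.
\]
The case $l=k$, $p=2$ proves the first claim. It also gives $|\dot\gamma_k|\ge1/3$, and hence $|\dot\gamma_l|\gtrsim M^{-(1+O(\eta))j}$.

Now $\Lambda^2\beta_l$ is given by the formula for $\beta_l$ with $\dot\gamma$ in place of $u$, and
\[
\frac{\|F_l\|}{|\dot\gamma_l|\,|\dot\gamma_{l+1}|}\le M^{(2+O(\eta))j}.
\]
By the preceding bounds, three differentiations multiply this estimate by at most $M^{-90-(3-O(\eta))j}$. So the third derivative of $\Lambda^2\sum\beta_l$ is at most $\sum_{j\ge1}M^{-90-(1-O(\eta))j}$. Taylor's formula finishes the proof.
\end{proof}

\begin{proposition}\label{rare}
There are $\delta_1\in(0,1/10)$, $n_0$ and $M_0$ such that for $n\ge n_0$ and $M\ge M_0$,
\[
\PP\big(\Delta(-n,0)\le\delta_1n,\ \ \Delta(0,n)\le\delta_1n,\ \ |s_{-n}\wedge s_n|\le M^{-n}\big)\le2^{-n}.
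\]
\end{proposition}

\begin{proof}
At each point of this event, one of the two coordinate vectors $v$ satisfies $|v\wedge s_{\pm n}|\ge0.6$. Fix $v$ and a line parallel to $v$. We estimate the length of the set $X$ of such points on this line. By \eqref{angle2}, on $X$ we have $|T_{\pm k}v|\ge\frac12\|T_{\pm k}\|$ for $n/10\le k\le n$.

\emph{Matching scales.} Fix a point of $X$. By \eqref{growth}, $|g(0,\pm j)-j|\le n/100$ for $0\le j\le n$. Consider the times $k\in[n/5,n/3]$ that are regular for $[0,n]$. By Lemma~\ref{follow}(b) with time reversed, $g(0,k)$ increases by at least $0.9$ from each such time to the next.

For each of them let $k'\le n$ be maximal with $g(0,-k')\le g(0,k)$. Then $n/10\le k'\le n/2$. A given $k'$ arises from at most $3L$ values of $k$. Discard $k$ unless $-k'$ is regular for $[-n,0]$. In the remaining cases the step after $-k'$ is good, so
\begin{equation}\label{match}
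M^{-2}\|T_k\|\le\|T_{-k'}\|\le\|T_k\|.
\end{equation}
If $\delta_1$ is small, then by \eqref{pliss} at least $n/10$ values of $k$ remain. Keep every third one, and define the integer $p$ by
\[
2^{-p}\le\tau^2/\|T_k\|<2^{1-p}.
\]

We obtain a \emph{pattern} of $r=\lfloor n/30\rfloor$ triples $(k_i,k_i',p_i)$. The three sequences are monotone, and $p_i+\log_2M\le p_{i+1}\le n\log_2M$. So there are at most $(c\log M)^n$ patterns, with $c$ absolute. Fix a pattern, and let $X'\subset X$ be the set of points that have it.

\emph{One scale.} Take a triple $(k,k',p)$ of the pattern and a dyadic interval $J$ of length $2^{-p}$ that meets $X'$. Put $t=0$ at a point of $X'\cap J$, and let $\Lambda=\|T_k\|$ at that point. Lemma~\ref{straight} applies on $J$, both to $k$ and to $-k'$.

Let $t\in X'\cap J$. The inequality preceding \eqref{angle} shows that $T_ks_n$ makes an angle at most $M^{-50}$ with the most contracted direction of $T_{k,n}$. Likewise $u_k$ makes an angle at most $M^{-50}$ with that of $T_{k,0}$. The same holds at time $-k'$. Both times are regular, so Lemma~\ref{follow}(d) identifies all four directions:
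\begin{itemize}
\item $u_k$ is horizontal up to $O(M^{-50})$, and $T_ks_n$ has slope $dx/dy=-M^{-10}(x_k^3+O(1/M))$;
\item $u_{-k'}$ is nearly vertical, and $T_{-k'}s_{-n}$ is horizontal up to $O(M^{-50})$.
\end{itemize}
By Lemma~\ref{straight}, $u_k$ and $u_{-k'}$ are constant on $J$ up to a relative error $O(M^{-50})$. Thus $x_k(t)=x_k(0)+\xi+O(M^{-50})$, where $\xi=\pm|u_k(0)|t$.

Write $s_{\pm n}\parallel v^\perp+\Theta_\pm v$. From \eqref{slope}, Lemma~\ref{straight} and \eqref{match}, on $X'\cap J$ we get
\[
M^{10}|u_k(0)|^2\Theta_+=P_+(\xi)-\xi^3+O(1/M),\qquad M^{10}|u_k(0)|^2\Theta_-=P_-(\xi)+O(1/M),
\]
where $P_\pm$ are polynomials of degree at most two. On the other hand $|\Theta_+-\Theta_-|\lesssim M^{-n}$ and $\Lambda\le M^{0.4n}$. So a fixed monic cubic in $\xi$ is $O(1/M)$ on $X'\cap J$. It follows that $\xi$ lies in three intervals of length $O(M^{-1/3})$.

In the variable $\xi$, the length of $J$ is comparable to $\tau^2=M^{-1/5}$. Hence, at any dyadic level with intervals of length at most $|J|/M$, the set $X'$ meets at most a fraction $M^{-1/8}$ of the subintervals of $J$.

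\emph{All scales.} Applying this at $p_1,\dots,p_{r-1}$ gives $|X'|\lesssim M^{-(r-1)/8}$. We sum over patterns and integrate over lines. The probability is at most a constant times $(c\log M)^nM^{-(r-1)/8}$, which is below $2^{-n}$ for large $n$ and $M$.
\end{proof}

Let $\mathcal E_n$ be the event that the event of Proposition~\ref{rare} occurs for some length $r\ge\sqrt n$ and some center $|j|\le n^2$. For large $n$, $\PP(\mathcal E_n)\lesssim n^22^{-\sqrt n}$.

\begin{lemma}\label{concat}
There is a constant $c_1$ such that outside $\mathcal E_n$, for $i\le j\le k$ with $|j|\le n^2$,
\[
\Delta(i,k)\le c_1\big(\Delta(i,j)+\Delta(j,k)+\sqrt n\big).
\]
\end{lemma}

\begin{proof}
Shift time so that $j=0$. Let $d$ be the sum in parentheses and $r=\lceil d/\delta_1\rceil$. It suffices to show that $g(i,0)+g(0,k)-g(i,k)\le2Lr$. This follows from the triangle inequality if $\min\{-i,k\}<r$.

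Otherwise $\Delta(-r,0)$ and $\Delta(0,r)$ are at most $\delta_1r$, so $|s_{-r}\wedge s_r|>M^{-r}$. By \eqref{angle2}, both $|s_r\wedge s_k|$ and $|s_{-r}\wedge s_i|$ are at most $M^{-3r/2}$. Thus $|s_i\wedge s_k|\ge M^{-r-1}$, and \eqref{angle} gives the claim.
\end{proof}

\subsection{Induction on scales}

\begin{proof}[Proof of Theorem~\ref{open}]
Put $w_n(j)=\Delta(j,j+n)/n$, $w_n=w_n(0)$ and $e_n=\E w_n$. Let $\delta_2=\delta/100$, and fix a power of two $\ell\ge30Lc_1/\delta$. We will choose a small $\theta>0$, then a large power of two $n_1$, and then $M$. Implicit constants are independent of these three choices.

Along orbit segments in $G$, the deficit per step is at most $\log_M4$. So for each fixed $n$, $e_n\to0$ as $M\to\infty$. In particular we can arrange $e_{\ell n_1}\le\theta$. We will prove that
\begin{equation}\label{goal}
e_N\le\theta\quad\Longrightarrow\quad e_{2N}\le\theta
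\end{equation}
for every power of two $N\ge\ell n_1$. Assume $e_N\le\theta$. Lemma~\ref{concat} and superadditivity give
\begin{equation}\label{apriori}
e_b\le2e_{2N}\lesssim\theta\qquad(1\le b\le2N).
\end{equation}

\emph{Step 1: intermediate deficits are summable.} Let $b$ run through a doubling sequence $b_0,2b_0,4b_0,\dots$ in $[n_1/4,2N]$. We claim that
\begin{equation}\label{inter}
\sum_b\PP\big(\delta_2/(4\ell)\le w_b\le5\delta_2\big)\lesssim\theta.
\end{equation}
The difference $w_{2b}-\frac12(w_b(0)+w_b(b))$ is bounded and nonnegative, and has mean $e_{2b}-e_b$. Hence
\[
\tfrac14\E(w_b(0)-w_b(b))^2\le\E w_b^2-\E w_{2b}^2+O(e_{2b}-e_b).
\]
The right side telescopes. By \eqref{apriori}, the mean square differences between $w_{2b}$ and either of its halves therefore have sum $O(\theta)$.

Let $\alpha=\delta_2/(8\ell)$, and let $\chi(w)$ be the squared distance from $w$ to the complement of $[\alpha,6\delta_2]$. Write $w=w_{4b}$, $w^-=w_b(0)$ and $w^+=w_b(3b)$. Then
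\[
\chi(w)\le2\chi(w^+)\mathbf 1_{\{w\le6\delta_2,\ w^-\ge\alpha\}}+2(w-w^+)^2+(w-w^-)^2.
\]
If $w\le6\delta_2$, then by \eqref{pliss} at least $b$ times in $[b,3b]$ are regular for $[0,4b]$. Average over these times, and apply Lemma~\ref{product} to the superlevel sets of $\chi$. Since $\PP(w_b\ge\alpha/2)\lesssim\theta$, we obtain
\[
\E\chi(w_{4b})\lesssim\theta\big(\E\chi(w_b)+b^{-2}\big)+\E(w-w^+)^2+\E(w-w^-)^2.
\]
Sum over $b$, using $\E\chi(w_b)\le e_b$ for the first two lengths. For small $\theta$ the terms $\theta\,\E\chi(w_b)$ are absorbed by the left side. So $\sum_b\E\chi(w_b)\lesssim\theta$, which proves \eqref{inter}.

\emph{Step 2: losses on both sides of a fast window are rare.} From now on $n$ runs through the powers of two in $[n_1,2N/\ell]$. Call the window $[j,j+n]$ \emph{fast} if $w_n(j)\le\delta_2$. Let $\mathcal B_n$ be the event that some fast window with $|j|\le\ell n$ satisfies
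\[
\Delta(j,j+\ell n)>2\delta_2n\qquad\text{and}\qquad\Delta(j+n-\ell n,j+n)>2\delta_2n.
\]
We claim that
\begin{equation}\label{twosided}
\sum_n\PP(\mathcal B_n)\lesssim\theta^2.
\end{equation}

At least $n/4$ times $p$ in the middle third of such a window are regular for it. For each of them, $\Delta(p,j+\ell n)\ge\delta_2n/2$. Indeed, otherwise $p$ would be regular for $[j,j+\ell n]$. Its past and future contracted directions would be nearly perpendicular by Lemma~\ref{follow}(d). Then \eqref{angle} would give $\Delta(j,j+\ell n)\le\frac32\delta_2n+1$, a contradiction.

Fix a power of two $\ell'\ge6L/\delta_2$. Let $b\ge n/4$ be the least multiple of $n/\ell'$ with $\Delta(p,p+b)\ge\delta_2n/2$. Then $b\le\ell n$ and $\Delta(p,p+b)\le\delta_2n$, so $p$ is regular for $[p,p+b]$. Define $a$ in the same way on the left.

There are boundedly many choices of $a/n$ and $b/n$. Average over $p$ and apply Lemma~\ref{product} to $\Delta(p-a,p)$ and $\Delta(p,p+b)$. This gives
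\[
\PP(\mathcal B_n)\lesssim\Big(\sum_b\PP\big(\delta_2/(4\ell)\le w_b\le5\delta_2\big)\Big)^2,
\]
where $b$ runs through the multiples of $n/\ell'$ in $[n/4,\ell n]$. As $n$ varies, these lengths form boundedly many doubling sequences. So \eqref{inter} implies \eqref{twosided}.

\emph{Step 3: most points lie in fast windows at all scales.} Let $Z$ be the event that for some $n$ in our range, no fast window of length $n$ contains $0$. If $0$ lies in a fast window of length $n$ but in none of length $2n$, then $\mathcal B_n$ occurs. Hence, for large $M$,
\begin{equation}\label{Z}
\PP(Z)\le e_{n_1}/\delta_2+\sum_n\PP(\mathcal B_n)\lesssim\theta^2.
\end{equation}

\emph{Step 4: most points are regular.} Suppose that neither $\mathcal B_n$ nor $\mathcal E_n$ occurs, and that $z_j\in Z$ for fewer than $n$ times $0\le j<\ell n$. Let $i\le\ell n$ be maximal with $\Delta(0,i)\le2\delta_2n$. Let $k\ge0$ be minimal with $\Delta(k,\ell n)\le2\delta_2n$.

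If $k>i+4n$, then $z_j\notin Z$ for some $j\in(i+n,i+2n]$. This gives a fast window strictly between $i$ and $k$, so $\mathcal B_n$ occurs. Therefore $k\le i+4n$, and $\Delta(i,\ell n)\le(2\delta_2+12L)n$. By Lemma~\ref{concat},
\[
\Delta(0,\ell n)\le15Lc_1n\le\delta\ell n/2.
\]
Thus $\Delta(0,k)\le\delta k$ whenever $\ell n/2<k\le\ell n$.

By the maximal ergodic inequality, our assumption on visits to $Z$ holds for all $n$ outside a set of probability at most $\ell\,\PP(Z)$. The lengths $k\le\ell n_1$ are handled by taking $M$ large. Taking $n_1$ large first, we conclude from \eqref{twosided} and \eqref{Z} that
\begin{equation}\label{regular}
\PP(0\text{ is not regular for }[0,2N])\lesssim\theta^2.
\end{equation}

\emph{Step 5: conclusion.} By stationarity,
\[
e_{2N}=\frac1{2N}\sum_{k=1}^{2N}\E\big[\Delta(0,k)-\Delta(1,k)\big],
\]
and each bracket lies in $[0,3L]$. Suppose that $z\in G$ and that $0$ is regular for $[0,2N]$. Lemma~\ref{follow}(d) gives $|T_1s_k|\le2/M$. Then \eqref{basis}, with $j=1$ and $w=s_k$, gives $\|T_{1,k}\|\lesssim\|T_k\|/M$. So the bracket is $O(1/\log M)$.

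Together with \eqref{regular}, this yields $e_{2N}\lesssim\theta^2$ for large $M$. For small $\theta$ we obtain \eqref{goal}. None of our choices depended on $N$ or on $f\in\mathcal U$.

By Kingman's theorem, $w_n$ converges almost everywhere to a limit $w_\infty$, and we have shown that $\E w_\infty\le\theta$. By \eqref{growth}, the largest exponent of $f$ is at least $(1-w_\infty)\log M$. It is therefore at least $\frac12\log M$ outside a set of probability $2\theta\le1/100$.
\end{proof}

\section{Concluding remarks}\label{s5}

We have shown that chaotic orbits fill a positive volume in an open set of ABC flows that accumulates at the whole integrable set $ABC=0$. The invariant tubes that we construct are extremely thin, and we have no useful estimates of their volume or of $\rho$ and $A_0$. In particular, we do not prove that most of a numerically visible layer is chaotic.

Theorem~\ref{main}(b) gives such flows arbitrarily close to $(A,B,C)=(0,1,1)$. It does not decide the case $B=C$ studied in \cite{MXYZ}, or the case $A=B=C$. The computations in \cite{He,Do} suggest the following.

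\begin{conjecture}
The flow \eqref{abc} has positive metric entropy whenever $ABC\ne0$.
\end{conjecture}

By the proof of Theorem~\ref{main}(a), it would suffice to find in each such flow one return map close to a separatrix map with large $\Omega$. The thin resonant layers inside the principal vortices are natural candidates. Using them would require control of exponentially small separatrix splitting.

\begin{thebibliography}{99}

\bibitem{Ar} V. I. Arnold, Sur la topologie des \'ecoulements stationnaires des fluides parfaits, \emph{C. R. Acad. Sci. Paris} 261 (1965).

\bibitem{AA} S. Aubry and G. Abramovici, Chaotic trajectories in the standard map: the concept of anti-integrability, \emph{Physica D} 43 (1990).

\bibitem{BC} M. Benedicks and L. Carleson, The dynamics of the H\'enon map, \emph{Ann. of Math.} 133 (1991).

\bibitem{BT} P. Berger and D. Turaev, On Herman's positive entropy conjecture, \emph{Adv. Math.} 349 (2019).

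\bibitem{Ch} S. Childress, New solutions of the kinematic dynamo problem, \emph{J. Math. Phys.} 11 (1970).

\bibitem{Chi} B. V. Chirikov, A universal instability of many-dimensional oscillator systems, \emph{Phys. Rep.} 52 (1979).

\bibitem{Do} T. Dombre, U. Frisch, J. M. Greene, M. H\'enon, A. Mehr and A. M. Soward, Chaotic streamlines in the ABC flows, \emph{J. Fluid Mech.} 167 (1986).

\bibitem{GTS} S. Gonchenko, D. Turaev and L. Shilnikov, Homoclinic tangencies of arbitrarily high orders in conservative and dissipative two-dimensional maps, \emph{Nonlinearity} 20 (2007).

\bibitem{He} M. H\'enon, Sur la topologie des lignes de courant dans un cas particulier, \emph{C. R. Acad. Sci. Paris} 262 (1966).

\bibitem{HZD} D.-B. Huang, X.-H. Zhao and H.-H. Dai, Invariant tori and chaotic streamlines in the ABC flow, \emph{Phys. Lett. A} 237 (1998).

\bibitem{MP} A. J. Maciejewski and M. Przybylska, Non-integrability of ABC flow, \emph{Phys. Lett. A} 303 (2002).

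\bibitem{MXYZ} T. McMillen, J. Xin, Y. Yu and A. Zlato\v s, Ballistic orbits and front speed enhancement for ABC flows, arXiv:1606.01461.

\bibitem{Mo1} J. Moser, The analytic invariants of an area-preserving mapping near a hyperbolic fixed point, \emph{Comm. Pure Appl. Math.} 9 (1956).

\bibitem{Mo2} J. Moser, On invariant curves of area-preserving mappings of an annulus, \emph{Nachr. Akad. Wiss. G\"ottingen Math.-Phys. Kl. II} (1962).

\bibitem{OA} OpenAI, Positive metric entropy for the standard map at large parameters, preprint, September 2026, github.com/openai/math.

\bibitem{Pe} Ya. B. Pesin, Characteristic Lyapunov exponents and smooth ergodic theory, \emph{Russian Math. Surveys} 32 (1977).

\bibitem{Sl} S. Slijep\v cevi\'c, Positivity of metric entropy of the standard map at large parameters, arXiv:2611.09361.

\bibitem{SL} W. Szumi\'nski and J. Llibre, Dynamics, periodic orbits and $C^1$ non-integrability of the ABC flow, arXiv:2609.17449.

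\bibitem{TZ} D. Treschev and O. Zubelevich, \emph{Introduction to the Perturbation Theory of Hamiltonian Systems}, Springer, 2010.

\bibitem{Tu} D. Turaev, Polynomial approximations of symplectic dynamics and richness of chaos in non-hyperbolic area-preserving maps, \emph{Nonlinearity} 16 (2003).

\bibitem{XY} J. Xin and Y. Yu, Asymptotic growth rates and strong bending of turbulent flame speeds of G-equation in steady two-dimensional incompressible periodic flows, \emph{SIAM J. Math. Anal.} 46 (2014).

\bibitem{XYZ} J. Xin, Y. Yu and A. Zlato\v s, Periodic orbits of the ABC flow with $A=B=C=1$, arXiv:1601.02724.

\bibitem{ZKLH} X.-H. Zhao, K.-H. Kwek, J.-B. Li and K.-L. Huang, Chaotic and resonant streamlines in the ABC flow, \emph{SIAM J. Appl. Math.} 53 (1993).

\bibitem{Zi} S. L. Ziglin, An analytic proof of the nonintegrability of the ABC-flow for $A=B=C$, \emph{Funct. Anal. Appl.} 37 (2003).

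\bibitem{Zl} A. Zlato\v s, Sharp asymptotics for KPP pulsating front speed-up and diffusion enhancement by flows, \emph{Arch. Ration. Mech. Anal.} 195 (2010).

\end{thebibliography}

\end{document}
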